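\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ff}{\mathfrak f}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\ex}{\mathrm{ex}}
\renewcommand{\Re}{\operatorname{Re}}
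\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Bubble towers for critical NLS]{Construction and classification of bubble tower solutions to the energy-critical Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of radial multi-bubble solutions to the focusing energy-critical nonlinear Schr\"odinger equation in dimensions $N\ge7$. For every $J\ge1$ and every radial radiation profile in the energy space, we construct a forward global solution that decomposes into $J$ concentric bubbles and this radiation. Consecutive phases differ by a right angle, and the $j$-th scale is of order $t^{-\alpha_j}$ with $\alpha_j=\frac12(\frac{N-2}{N-6})^{j-1}-\frac12$. Conversely, every radial solution that decomposes into decoupled bubbles and radiation is forward global and has these phases and rates. The proofs rest on a Morawetz-type estimate around slowly moving multi-bubbles, in the spirit of the one introduced by Hwang and Kim for wave maps.
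\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the \emph{focusing energy-critical nonlinear Schr\"odinger equation}
\begin{equation}\label{NLS}
i\pa_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p=\frac{N+2}{N-2},\tag{NLS}
\end{equation}
for a complex-valued function $u(t,x)$, $x\in\R^N$. Put $D=\frac{N-2}2$. The flow conserves the \emph{energy}
\[
E[u]=\int_{\R^N}\Big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Big)dx.
\]
Both the equation and the energy are invariant under \emph{scaling and phase rotation}, $u\mapsto e^{i\theta}\lam^{-D}u(\lam^{-2}t,\lam^{-1}x)$. We work in the radial energy space $\cE=\dot H^1_{\mathrm{rad}}(\R^N)$, where \eqref{NLS} is locally well-posed \cite{CW,TV,KVnotes}. The nonzero static solutions in $\cE$ are the \emph{bubbles} $e^{i\theta}W_\lam$, where
\[
W(r)=\Big(1+\frac{r^2}{N(N-2)}\Big)^{-D},\qquad W_\lam=\lam^{-D}W(\cdot/\lam),\qquad r=|x|.
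\]

The soliton resolution conjecture predicts that a solution bounded in $\cE$ satisfies
\begin{equation}\label{SR}
u(t)=\sum_{j=1}^Je^{i\theta_j(t)}W_{\lam_j(t)}+e^{it\Delta}v+o_{\dot H^1}(1),\qquad \lam_1(t)\gg\dots\gg\lam_J(t),
\end{equation}
as $t$ tends to the maximal time $T_+$, with $v\in\cE$, and with $\lam_1(t)\to0$ if $T_+<\infty$. Its analogue for the radial wave equation is a theorem \cite{DKM,JL}, but for \eqref{NLS} it is open. A separate problem is to decide which numbers $J$, phases, scales and radiations can occur in \eqref{SR}.

The dynamics below and at the energy of $W$ were studied in \cite{KM,KV,DM}. Solutions with one concentrating bubble were constructed for $N=3$ in \cite{OP,Schmid,TKim2}. Jendrej \cite{J17} constructed a solution with $J=2$ and $v=0$ for $N\ge7$. Its two phases form a right angle, and he stated the expectation that no other angle is possible \cite[Section~1.2]{J17}. Jendrej, Li and Xu \cite{JLX} extended the construction to $N=6$. We know of no earlier example with $J\ge3$, and of no classification with $J\ge2$.

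\subsection{Main results}

We solve the second problem for $N\ge7$ and all $J\geq1$. Define
\begin{equation}\label{constants}
\kappa=\frac{\int W^p}{\int W^2},\qquad
\alpha_j=\frac12\Big(\frac{N-2}{N-6}\Big)^{j-1}-\frac12,\qquad
\gamma_1=1,\quad \gamma_j=\Big(\frac{\alpha_j}{\kappa}\gamma_{j-1}^D\Big)^{\frac1{D-2}}.
\end{equation}

\begin{thm}[Construction of bubble towers]\label{thm:exist}
Let $N\ge7$, $J\ge1$, $\lam_\infty>0$, $\theta_\infty\in\R$ and $u_+\in\cE$. There is a radial solution $u$ to \eqref{NLS}, defined for all large $t$, such that
\begin{equation}\label{tower}
\lim_{t\to+\infty}\Big\|u(t)-e^{i\theta_\infty}\sum_{j=1}^J(-i)^{j-1}W_{\lam_\infty^{1+2\alpha_j}\gamma_jt^{-\alpha_j}}-e^{it\Delta}u_+\Big\|_{\dot H^1}=0.
\end{equation}
\end{thm}

\begin{thm}[Classification]\label{thm:class}
Let $N\ge7$ and $J\ge1$. There is $\delta>0$ with the following property. Let $u$ be a radial solution to \eqref{NLS} with maximal forward time $T_+$. Suppose that, for some $v\in\cE$ and some functions $\lam_j(t)>0$, $\theta_j(t)\in\R$,
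\begin{equation}\label{near}
\limsup_{t\to T_+}\Big\{\Big\|u(t)-\sum_{j=1}^Je^{i\theta_j(t)}W_{\lam_j(t)}-e^{it\Delta}v\Big\|_{\dot H^1}+\sum_{j=2}^J\frac{\lam_j(t)}{\lam_{j-1}(t)}\Big\}<\delta.
\end{equation}
If $T_+<\infty$, suppose also that $\lam_1(t)\to0$ or that $v=0$. Then $T_+=+\infty$, and \eqref{tower} holds for some $\lam_\infty>0$, $\theta_\infty\in\R$ and $u_+\in\cE$.
\end{thm}

\begin{rem}
For $N\ge7$, the asymptotics \eqref{tower} are thus exactly the instances of \eqref{SR} with $J\ge1$. In particular, \eqref{SR} with $J\geq1$ never occurs at a finite blow-up time, and Jendrej's expectation is correct for any number of bubbles. The radiation need not be small, smooth or localized. Theorem~\ref{thm:class} also proves soliton resolution for radial solutions that remain near $J$-bubble configurations. We do not prove that every bounded solution satisfies \eqref{SR}. The case $J=1$ is included because the proof covers it; for that case see also the result of Perelman mentioned in \cite[Section~1.2]{J17}.
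\end{rem}

\begin{rem}[On method and novelty]
The central idea is due to Hwang and Kim \cite{HK}, who constructed towers for $k$-corotational wave maps with $k\ge3$. They observed that control of $r^{-2}g$ in $L^2$, where $g$ is the remainder, gains a factor $\lam_j$ at the $j$-th scale, and so justifies all the modulation equations without modified profiles. They propagated this control with a multi-bubble Morawetz estimate, assembled from one single-bubble estimate per scale.

For \eqref{NLS}, the norm $\|r^{-2}g\|_{L^2_{t,x}}$ scales like the energy. We can therefore use this idea with no extra regularity, which is what makes a classification possible. The functional of \cite{HK} relies on the Bogomol'nyi factorization, whereas our linearized operator is not self-adjoint and has an unstable eigenvalue. We instead glue \emph{integrated} single-bubble estimates. The result, Proposition~\ref{prop:Mor}, is our main new tool. It requires only that each bubble move slowly on its own time scale, and its constant does not depend on the total displacement of the bubbles.
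\end{rem}

\begin{rem}[Lower dimensions]
We use $N\ge7$ through $r^{-D}W\in L^1$. Theorem~\ref{thm:class} has no analogue with power rates for $N=6$, where the system \eqref{ODE} below gives exponential concentration. For $N=3$, bubbling in finite time does occur \cite{Schmid,TKim2}.
\end{rem}

\begin{rem}[Related works]
Towers of arbitrary length were also constructed for wave maps with $k=2$ by Krieger and Palacios \cite{KP}, and for equivariant Schr\"odinger maps by Yin \cite{Yin}, who adapts the functional of \cite{HK} at the $\dot H^3$ level. For parabolic equations see \cite{dPMW,KimMerle,JeongKim}. The passage from a spacetime bound to universal rates follows Kim and Merle \cite{KimMerle}, where the bound comes from dissipation and the same exponents $\alpha_j$ appear. T.~Kim proved the absence of nonzero embedded eigenvalues for the linearization at $W$ \cite{TKim1}, and a single-bubble Morawetz-type estimate for $N=3$ \cite{TKim2}.
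\end{rem}

\subsection{Notation}

\subsubsection{Basic notation}
\begin{itemize}
\item Throughout, $N\ge7$, so $D\ge\frac52$ and $p-1=2/D\in(0,1)$. Implicit constants may depend on $N$ and $J$. All functions on $\R^N$ are radial.
\item $\la\psi,g\ra=\Re\int_{\R^N}\bar\psi g$, $\Lambda=r\pa_r+D$, and $f'(z)$ is the real derivative of $f$. The function $\chi:\R\to[0,1]$ is smooth, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$.
\item We use the norms
\begin{gather*}
\|g\|_*=\|r^Dg\|_{L^\infty},\qquad \|g\|_X=\|r^{-1}\pa_rg\|_{L^2},\qquad \|F\|_Y=\|r\pa_rF\|_{L^2},\\
\|g\|_+=\|e^{is\Delta}g\|_{L^2_s([0,\infty);X)}.
\end{gather*}
The spaces $X$ and $Y$ are the corresponding completions of $C_c^\infty$.
\end{itemize}

\subsubsection{Notation for multi-bubbles}
\begin{itemize}
\item The parameters are $\zeta_j=(\zeta_{j,1},\zeta_{j,2})=(\log\lam_j,\theta_j)$ for $1\le j\le J$. We write
\[
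\psi_{;j}=e^{i\theta_j}\lam_j^{-D}\psi(\cdot/\lam_j),\qquad W_j=|W_{;j}|,\qquad \cW=\cW(\zeta)=\sum_jW_{;j}.
\]
\item For $2\le j\le J$, let $\mu_j=\lam_j/\lam_{j-1}$ and $\phi_j=\theta_j-\theta_{j-1}$. Set $\mu_1=\mu_{J+1}=0$ and
\[
\mu=\max_j\mu_j,\qquad \sigma_j=\lam_j^{-2}\mu_j^D,\qquad \cD=\sum_j\sigma_j\mu_j^{1/4}.
\]
\item The value at the origin of the bubbles larger than the $j$-th is $c_j=\sum_{l<j}e^{i\theta_l}\lam_l^{-D}$. We put $\Sigma_j=\kappa\lam_j^{D-2}e^{i\theta_j}\bar c_j$, so that
\begin{equation}\label{Sigma}
\Sigma_1=0,\qquad \Sigma_j=\kappa\sigma_j\big(e^{i\phi_j}+O(\mu_{j-1})\big)\quad(j\ge2).
\end{equation}
\item Given a remainder $g$, we write $\ell_j[\psi]=\lam_j^{-2}\la\psi_{;j},g\ra$ and $\cN=f(\cW+g)-\sum_jf(W_{;j})$.
\end{itemize}

\subsection{Strategy of proof and organization of paper}

We write $u=\cW+g$, where $g$ satisfies local orthogonality conditions. The remainder $g$ contains the radiation, so it is small in $\|\cdot\|_*$ but only bounded in $\cE$. The formal equations for the parameters are
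\begin{equation}\label{ODE}
\frac{\lam_j'}{\lam_j}=\kappa\sigma_j\sin\phi_j,\qquad \theta_j'=D\kappa\sigma_j\cos\phi_j.
\end{equation}
They have the exact solution $\lam_j^{\ex}=\gamma_jt^{-\alpha_j}$, $\theta_j^{\ex}=-(j-1)\frac\pi2$, for which $\kappa\sigma_j=\alpha_j/t$.

Section~\ref{sec:prelim} collects preliminary estimates, and Section~\ref{sec:Mor} proves the Morawetz estimate. In Section~\ref{sec:mod} we show that corrected parameters obey \eqref{ODE}, with $\Sigma_j$ in place of $\kappa\sigma_je^{i\phi_j}$, up to an error $O(\|g\|_X^2+\cD)$. The Morawetz estimate and a Lyapunov function for \eqref{ODE} show that this error is integrable in time. Theorem~\ref{thm:class} then reduces to an ODE argument (Section~\ref{sec:class}). Theorem~\ref{thm:exist} follows from the same estimates and a backward construction with shooting, as in \cite{Merle,Martel,CMM,J17,HK} (Section~\ref{sec:exist}).

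\section{Preliminaries}\label{sec:prelim}

\subsection{Free flow and Cauchy theory}

The radial Sobolev and Hardy inequalities give
\begin{equation}\label{Hardy}
\|g\|_*\lesssim\|g\|_{\dot H^1},\qquad \|r^{-2}g\|_{L^2}\lesssim\|g\|_X,\qquad \|F\|_{L^2}\lesssim\|F\|_Y.
\end{equation}
The Kato--Yajima estimate $\|r^{-1}e^{it\Delta}\psi\|_{L^2_{t,x}}\lesssim\|\psi\|_{L^2}$ \cite{KY} and its dual, applied to gradients, give
\begin{equation}\label{Kato}
\|e^{it\Delta}v\|_{L^2(\R;X)}\lesssim\|v\|_{\dot H^1},\qquad
\Big\|\int e^{-it\Delta}F(t)\,dt\Big\|_{\dot H^1}\lesssim\|F\|_{L^2(\R;Y)}.
\end{equation}
Hence, if $\pa_tg-i\Delta g\in L^2(I;Y)$, then $e^{-it\Delta}g(t)$ converges in $\cE$ at both ends of $I$. Moreover,
\begin{equation}\label{decay}
\|e^{it\Delta}v\|_*\to0\quad\text{as }t\to\infty,\qquad v\in\cE.
\end{equation}
For Schwartz $v$, this follows from dispersion on $r\le R$ and from $r^D|\psi(r)|\lesssim r^{-1/2}\|\psi\|_{H^1}$ on $r\ge R$. The general case follows by density.

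We use the following facts from the Cauchy theory \cite{CW,TV,KVnotes}. Data in $\cE$ generate a maximal solution, which is unique in $C_t\cE$, conserves the energy, and depends continuously on the data on compact time intervals. A solution that stays in a compact subset of $\cE$ as $t$ tends to a finite time extends past that time. Locally in time, $\nabla f(u)\in L^2_tL^{2N/(N+2)}_x$. The Lorentz form of the endpoint Strichartz estimate \cite{KT} then gives $\nabla u\in L^2_tL^{2N/(N-2),2}_x$ locally in time. Since $r^{-1}\in L^{N,\infty}$, we have $u\in L^2_{t,\mathrm{loc}}X$.

\subsection{Linearized operator and coercivity estimates}

Let $L_+=-\Delta-pW^{p-1}$, $L_-=-\Delta-W^{p-1}$ and $\cL=i(\Delta+f'(W))$. For real $a,b$ we have $\cL(a+ib)=L_-b-iL_+a$. Let $\cL^*$ be the adjoint for $\la\cdot,\cdot\ra$, and put
\[
e_1=-\Lambda W,\quad e_2=iW,\qquad \psi_1=\frac{W}{\|W\|_{L^2}^2},\quad \psi_2=\frac{-i\Lambda W}{\|W\|_{L^2}^2}.
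\]
From $L_+\Lambda W=L_-W=0$ and $\la W,\Lambda W\ra=-\|W\|_{L^2}^2$ we obtain
\[
\cL e_k=0,\qquad \cL^*\psi_k=0,\qquad \la\psi_k,e_l\ra=\delta_{kl}.
\]
Fix $Z_1,Z_2\in C_c^\infty$ with $\la Z_k,e_l\ra=\delta_{kl}$.

By \cite[Section~2]{J17}, there are $\kappa_0>0$ and nonzero Schwartz functions $\cY^\pm$ with $\cL^*\cY^\pm=\pm\kappa_0\cY^\pm$, such that
\begin{equation}\label{coer1}
\|w\|_{\dot H^1}^2-\la f'(W)w,w\ra\ge c\|w\|_{\dot H^1}^2-C\sum_\pm\la\cY^\pm,w\ra^2
\end{equation}
for all $w\in\cE$ with $\la\psi_1,w\ra=\la\psi_2,w\ra=0$. Note that $\la\cY^\pm,e_k\ra=0$. Hence the set $\Psi=\{Z_1,Z_2,\cY^+,\cY^-\}$ is linearly independent over $\R$.

\begin{lem}[Coercivity]\label{lem:coer}
Let $\cQ_\zeta(w)=\|w\|_{\dot H^1}^2-\sum_j\la f'(W_{;j})w,w\ra$. There are $c,C>0$ such that, if $\mu$ is small, then
\[
\cQ_\zeta(w)\ge c\|w\|_{\dot H^1}^2-C\sum_j\sum_{\psi\in\Psi}\lam_j^{-4}\la\psi_{;j},w\ra^2,\qquad w\in\cE.
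\]
\end{lem}

\begin{proof}
Write $w=\tilde w+b_1e_1+b_2e_2$ with $\la\psi_k,\tilde w\ra=0$. Replacing $w$ by $\tilde w$ changes neither the left side of \eqref{coer1} nor $\la\cY^\pm,w\ra$. Also $|b_k|\lesssim|\la Z_k,w\ra|+\|\tilde w\|_{\dot H^1}$. So, for some $c\in(0,1)$ and $C>0$,
\[
\mathcal K(w):=\la f'(W)w,w\ra-C\sum_{\psi\in\Psi}\la\psi,w\ra^2\le(1-c)\|\pa_rw\|_{L^2}^2 .
\]
The form $\mathcal K$ is compact in the variable $\pa_rw\in L^2$, so it is the norm limit of its compressions to the annuli $|\log r|\le M$. For large $M$, therefore,
\[
\mathcal K(w)\le(1-c)\|\one_{|\log r|\le M}\pa_rw\|_{L^2}^2+\frac c{2J}\|w\|_{\dot H^1}^2.
\]
Rescale this to each bubble and sum. The $J$ annuli are disjoint if $\mu<e^{-2M}$.
\end{proof}

\subsection{Estimates for multi-bubble interactions}

\begin{lem}\label{lem:int}
Let $g\in\cE$. Let $\eps$ and $\Xi$ satisfy $\|g\|_*+\mu^{1/2}\le\eps\le1$ and $\|g\|_X+\cD^{1/2}\le\Xi\le\infty$, and put $\xi_j=\min\{\eps,\lam_j\Xi\}$. Then
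\begin{gather}
\Big\|\cN-\sum_jf'(W_{;j})g\Big\|_Y\lesssim\eps^{p-1}\|g\|_X+\cD^{1/2},\label{intY}\\
\int W_j\big|\cN-f'(W_{;j})(g+c_j)\big|\lesssim\xi_j^2,\qquad \int W_j^p|c_j|\lesssim\xi_j^{3/2},\label{intL1}\\
\lam_l^{-2}\int W_jW_l\lesssim\mu^{1/2},\qquad \xi_l\lam_l^{-2}\int W_jW_l\lesssim\xi_j^2\qquad(l\ne j).\label{intcross}
\end{gather}
Moreover, for $w\in\cE$ with $\|w\|_{\dot H^1}\le1$,
\begin{equation}\label{intE}
E[\cW+w]=JE[W]+\tfrac12\cQ_\zeta(w)+O(\|w\|_{\dot H^1}^{p+1}+\mu).
\end{equation}
\end{lem}

The proof is given in Appendix~\ref{app:int}.

\subsection{Decomposition}

\begin{lem}[Static modulation]\label{lem:dec}
There are $\delta_0,C>0$ with the following property. Let $u\in\cE$ and $\zeta^0$ satisfy $d:=\|u-\cW(\zeta^0)\|_*+\mu(\zeta^0)^{1/2}<\delta_0$. Then there is $\zeta$ such that $g=u-\cW(\zeta)$ satisfies
\begin{equation}\label{orth}
\ell_j[Z_k]=0\qquad(1\le j\le J,\ k=1,2)
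\end{equation}
and $|\zeta-\zeta^0|+\|g\|_*+\mu^{1/2}\le Cd$. With phases taken modulo $2\pi$, $\zeta$ is determined by \eqref{orth} and $\|g\|_*+\mu^{1/2}\le C\delta_0$, and it depends continuously on $u$. It is $C^1$ in time along curves with $u\in C_t\cE$ and $\pa_tu\in C_tH^{-1}_{\mathrm{loc}}$.
\end{lem}

\begin{proof}
The map $\zeta\mapsto(\ell_j[Z_k])_{j,k}$ is $O(d)$ at $\zeta^0$. By \eqref{intcross}, its Jacobian near $\zeta^0$ is $-\mathrm{Id}+O(d+|\zeta-\zeta^0|)$. The contraction principle gives a zero at distance $O(d)$ from $\zeta^0$, which is unique in a ball of fixed radius. The implicit function theorem gives the regularity statements.

In the variable $\log r$, the function $r^D\cW$ is a sum of $J$ distant translates of one exponentially decaying bump, multiplied by the phases. So any two parameters with $\|g\|_*+\mu^{1/2}\le C\delta_0$ differ by $o_{\delta_0\to0}(1)$, and the local uniqueness applies.
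\end{proof}

\section{Morawetz estimate near multi-bubble}\label{sec:Mor}

Under \eqref{orth}, the modulation terms contribute to the linear part of the equation for $g$. We therefore define the real-linear operators
\begin{equation}\label{defB}
\cB_jg=if'(W_{;j})g-\lam_j^{-2}\sum_{k=1}^2\ell_j[\cL^*Z_k]\,e_{k;j},\qquad
\Pi_jg=\lam_j^{-1}(\ell_j[Z_1],\ell_j[Z_2]).
\end{equation}
For $\zeta_j=0$ we denote them by $\cB$ and $\Pi$. This section proves a spacetime estimate for $\pa_t-i\Delta-\sum_j\cB_j$. We treat in turn no bubble, one fixed bubble, and $J$ moving bubbles.

\subsection{The free Duhamel operator}

We identify both $X$ and $Y$ with $H=L^2((0,\infty),dr)$, through
\[
g\mapsto r^{\frac{N-3}2}\pa_rg\qquad\text{and}\qquad F\mapsto r^{\frac{N+1}2}\pa_rF.
\]
\emph{Cutoffs composed with operators in this section act by multiplication in $H$.} Let $\cH=L^2(\R;H)$. The Duhamel operator $F\mapsto\int_{-\infty}^te^{i(t-s)\Delta}F(s)ds$ becomes
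\[
\cT h(t)=\int_{-\infty}^tr^{-1}e^{-i(t-s)H_0}r^{-1}h(s)\,ds,\qquad H_0=-\pa_r^2+\frac{N^2-1}{4r^2}.
\]
On the time frequency $e^{-i\tau t}$ it acts by $\cT(\tau)=-ir^{-1}(H_0-\tau-i0)^{-1}r^{-1}$. Write $r_<=\min(r,r')$ and $r_>=\max(r,r')$. The kernel of $\cT(\tau)$ satisfies
\begin{equation}\label{kernel}
\cT(\tau;r,r')=\frac{\pi}{2\sqrt{rr'}}J_{N/2}(\sqrt\tau r_<)H^{(1)}_{N/2}(\sqrt\tau r_>),\qquad
|\cT(\tau;r,r')|\lesssim\frac1{r_>(1+|\tau|^{1/2}r_<)}.
\end{equation}
The bound follows from the asymptotics of Bessel functions at $0$ and $\infty$. It holds for all $\Im\tau\ge0$, with $\Im\sqrt\tau\ge0$, and the kernel is continuous in $\tau$ there, including at $\tau=0$.

Let $\one_m$ be the indicator of $2^m\le r<2^{m+1}$. By \eqref{kernel} and dominated convergence, $\one_m\cT(\tau)\one_n$ is Hilbert--Schmidt with norm $O(2^{-|m-n|/2})$, is continuous in $\tau$, and tends to $0$ as $|\tau|\to\infty$. By Plancherel's theorem and Schur's test, $\cT$ is bounded on $\cH$.

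A \emph{box} is a set $Q=[t_Q,t_Q+r_Q^2)\times[r_Q,2r_Q)$ with $r_Q\in2^{\mathbb Z}$ and $t_Q\in r_Q^2\mathbb Z$. The boxes partition $\R\times(0,\infty)$. For $A\ge2$, write $Q\sim Q'$ if
\[
A^{-1}\le r_Q/r_{Q'}\le A\qquad\text{and}\qquad|t_Q-t_{Q'}|\le A^2r_Qr_{Q'}.
\]
Each box is related to $O_A(1)$ boxes.

\begin{lem}[Almost locality]\label{lem:local}
Let $\cT_A=\sum_{Q\sim Q'}\one_Q\cT\one_{Q'}$. Then $\|\cT-\cT_A\|_{\cH\to\cH}\lesssim A^{-1/2}$.
\end{lem}

\begin{proof}
The blocks $\one_m\cT\one_n$ with $2^{|m-n|}>A$ contribute $O(A^{-1/2})$. If $2^{|m-n|}\le A$, then $\one_m(\cT-\cT_A)\one_n$ is obtained by restricting the time kernel of $\one_m\cT\one_n$ to a subset of $\{|t-s|\ge\frac12A^22^{m+n}\}$. The dispersive estimate on $\R^N$ gives
\[
\|\one_mr^{-1}e^{-itH_0}r^{-1}\one_n\|_{H\to H}\lesssim2^{-m-n}(2^{m+n}/|t|)^{N/2}.
\]
By Young's inequality, each such block has norm $O(A^{2-N})$. These blocks lie on $O(\log A)$ diagonals.
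\end{proof}

\subsection{Estimate near single-bubble}

We have
\[
r\pa_r(f'(W)g)=r^2f'(W)\,(r^{-1}\pa_rg)+r^3\pa_r(f'(W))\,(r^{-2}g),
\]
and both coefficients vanish at $r=0$ and $r=\infty$. By \eqref{Hardy} and Rellich's theorem, $\cB:H\to H$ is thus the sum of a compact operator and a multiplication by a continuous real $2\times2$ matrix vanishing at $0$ and $\infty$. Consequently,
\begin{equation}\label{Bloc}
\|\one_{|\log r|\ge M}\cB\|+\|\cB\one_{|\log r|\ge M}\|+\|\Pi\one_{|\log r|\ge M}\|\to0\quad\text{as }M\to\infty.
\end{equation}
The operators $\cB_j,\Pi_j$ are obtained from $\cB,\Pi$ through the isometry $h\mapsto e^{i\theta_j}\lam_j^{-1/2}h(\cdot/\lam_j)$. The same structure shows that they are uniformly continuous functions of $\zeta_j$ in operator norm.

The next lemma is a limiting absorption argument; compare \cite[Section~4]{TKim2}. Since $h$ is assumed square integrable over all time, the eigenvalues $\pm\kappa_0$ play no role.

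\begin{lem}[One fixed bubble]\label{lem:single}
For all $h\in\cH$,
\[
\|h\|_\cH\lesssim\|(1-\cT\cB)h\|_\cH+\|\Pi h\|_{L^2(\R)}.
\]
By symmetry, the same estimate holds for $\cB_j,\Pi_j$ with any constant $\zeta_j$.
\end{lem}

\begin{proof}
We complexify: for $g=a+ib$ we allow $a$ and $b$ to be complex-valued. On the components $(a+ib,a-ib)$, the symbol of $\cT$ is $\operatorname{diag}(\cT(\tau),\overline{\cT(-\tau)})$. Let $K(\tau)$ be its product with $\cB$. By \eqref{Bloc} and the properties of the blocks $\one_m\cT(\tau)\one_n$, the operator $K(\tau)$ is compact, is norm continuous in $\tau\in\R$, and tends to $0$ as $|\tau|\to\infty$.

By Plancherel's theorem it suffices to prove $\|h\|\lesssim\|(1-K(\tau))h\|+|\Pi h|$ uniformly in $\tau$. If this fails, compactness gives $\tau\in\R$ and $h\ne0$ with $h=K(\tau)h$ and $\Pi h=0$. After complex conjugation we may assume $\tau\ge0$. The corresponding $a,b\in X$ solve
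\begin{equation}\label{ab}
-i\tau a=L_-b+d_1\Lambda W,\qquad -i\tau b=-L_+a-d_2W
\end{equation}
for some $d_1,d_2\in\mathbb C$. Indeed, the $r$-derivatives of these equations hold. No constants of integration appear, because every term tested against $\chi(r/R)$ is $O(R^{N/2+2})=o(R^N)$. As $r^{-2}a,r^{-2}b\in L^2$, the equations hold across the origin, and $a,b$ are smooth.

Let $\tau=0$. Test the two equations against $\chi(r/R)W$ and $\chi(r/R)\Lambda W$ respectively. The terms containing $L_\pm$ are $O(R^{1-D})$. Since $\la W,\Lambda W\ra\ne0$, we get $d_1=d_2=0$. So $a$ and $b$ are multiples of $\Lambda W$ and $W$.

Let $\tau>0$. Put $\tilde a=a+\frac{d_1}{i\tau}\Lambda W$ and $\tilde b=-i(b-\frac{d_2}{i\tau}W)$. Then $L_+\tilde a=-\tau\tilde b$ and $L_-\tilde b=-\tau\tilde a$. The component $a+ib$ lies in the range of $\cT(\tau)$, so \eqref{kernel} and dominated convergence give
\[
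r^{\frac{N-1}2}\pa_r(\tilde a-\tilde b)=ce^{i\sqrt\tau r}+o(1)\quad\text{as }r\to\infty .
\]
Lemma~\ref{lem:spec} gives $\tilde a=\tilde b=0$. Again $a$ and $b$ are multiples of $\Lambda W$ and $W$.

In both cases $\Pi h=0$ forces $h=0$, a contradiction.
\end{proof}

\subsection{Estimate near multi-bubble}

We now add up the single-bubble estimates over all scales and all time windows. The localization is of the kind used for band-dominated operators \cite{RRS}. Estimates with data at both ends of the time interval appear in \cite{MST} for waves on slowly varying backgrounds.

\begin{prop}[Morawetz estimate around $\cW$]\label{prop:Mor}
There is $\delta_1>0$ with the following property. Let $I=[t_0,t_1]$, and let $\zeta\in C^1(I)$ satisfy $\mu\le\delta_1$ and $\lam_j^2|\zeta_j'|\le\delta_1$ for all $j$. Suppose that $g\in C(I;\cE)\cap L^2(I;X)$ satisfies \eqref{orth} and
\[
\pa_tg=i\Delta g+\sum_j\cB_jg+G .
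\]
Then, with a constant independent of $I$ and $\zeta$,
\begin{equation}\label{Mor}
\|g\|_{L^2(I;X)}\lesssim\|g(t_0)\|_++\|g(t_1)\|_++\|G\|_{L^2(I;Y)}.
\end{equation}
\end{prop}

\begin{proof}
\underline{Step 1: Reduction.} Extend $\zeta$ by constants outside $I$. Let $h\in\cH$ represent $\one_Ig$, and put $B=\sum_j\cB_j$. By Duhamel's formula, $h_0:=(1-\cT B)h$ represents
\[
\one_{t\ge t_0}e^{i(t-t_0)\Delta}g(t_0)-\one_{t\ge t_1}e^{i(t-t_1)\Delta}g(t_1)+\int_{-\infty}^te^{i(t-s)\Delta}\one_IG\,ds .
\]
So $\|h_0\|$ is bounded by the right side of \eqref{Mor}, and it remains to prove $\|h\|\lesssim\|h_0\|$.

We will choose $A$ large, then $M$ large, and set $\delta_1=e^{-6M}$. Write $o_M(1)$ for quantities that tend to $0$ as $M\to\infty$ with $A$ fixed. Let $\chi^j(t,r)=\chi(M^{-1}\log(r/\lam_j(t)))$. From $h=h_0+\cT Bh$ and \eqref{Bloc},
\begin{equation}\label{glue1}
\|h\|\lesssim\|h_0\|+\sum_j\|\chi^jh\|+o_M(1)\|h\|.
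\end{equation}

\underline{Step 2: Freezing the parameters.} Fix $j$ and let $s(t)=\int_0^t\lam_j^{-2}$, so that $|d\zeta_j/ds|\le\delta_1$. For $n\in\mathbb Z$, put
\[
\varphi_n(t,r)=\chi(e^{-5M}s(t)-n)\,\chi^j(t,r).
\]
Then $(\chi^j)^2\le\sum_n\varphi_n^2\le4$. Let $\cB^n,\Pi^n$ be the values of $\cB_j,\Pi_j$ at $s=ne^{5M}$.

On the time support of $\varphi_n$, the parameter $\zeta_j$ varies by $O(e^{-M})$. On the support of $\chi^j$, we have $|\log(r/\lam_l)|\ge4M$ for $l\ne j$. By \eqref{Bloc} and uniform continuity, for $t$ in the time support of $\varphi_n$,
\[
\|\chi^jB(t)-\cB^n\chi^j\|+\|\Pi^n\chi^j-\Pi_j(t)\|=o_M(1).
\]
Since $\Pi_jh=0$, it follows that
\begin{equation}\label{glue2}
\sum_n\Big(\|(\varphi_nB-\cB^n\varphi_n)h\|^2+\|\Pi^n\varphi_nh\|_{L^2(\R)}^2\Big)\le o_M(1)\|h\|^2 .
\end{equation}

\underline{Step 3: Commutators.} Suppose that $Q\sim Q'$ and that $Q\cup Q'$ contains a point $(t,r)$ of the support of $\varphi_n$. Every $(t',r')\in Q\cup Q'$ then satisfies
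\[
|\log(r'/r)|\lesssim_A1,\qquad |t'-t|\lesssim_Ar^2\le e^{4M}\lam_j(t)^2.
\]
As $|(\lam_j^2)'|\le2\delta_1$, we obtain $\lam_j(t')/\lam_j(t)=1+O_A(e^{-2M})$ and $|s(t')-s(t)|\lesssim_Ae^{4M}$. Hence $\varphi_n$ differs from a constant by $O_A(M^{-1})$ on $Q\cup Q'$, and
\[
Q\cup Q'\subset S_n:=\{|e^{-5M}s-n|\le3\}.
\]
Constants commute with $\one_Q\cT\one_{Q'}$, so $\|[\varphi_n,\one_Q\cT\one_{Q'}]\|\lesssim_AM^{-1}$. Schur's test gives $\|[\varphi_n,\cT_A]q\|\lesssim_AM^{-1}\|\one_{S_n}q\|$ for $q\in\cH$. The sets $S_n$ have bounded overlap. For $\cT-\cT_A$ we use Lemma~\ref{lem:local} and $\sum_n\varphi_n^2\le4$. Altogether,
\begin{equation}\label{glue3}
\sum_n\|[\varphi_n,\cT]q\|^2\lesssim(A^{-1}+o_M(1))\|q\|^2 .
\end{equation}

\underline{Step 4: Summation.} We have
\[
(1-\cT\cB^n)\varphi_nh=\varphi_nh_0+[\varphi_n,\cT]Bh+\cT(\varphi_nB-\cB^n\varphi_n)h.
\]
Apply Lemma~\ref{lem:single} to $\varphi_nh$, square, and sum in $n$. By \eqref{glue2} and \eqref{glue3},
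\[
\|\chi^jh\|\lesssim\|h_0\|+(A^{-1/2}+o_M(1))\|h\|.
\]
Insert this into \eqref{glue1}. For large $A$ and $M$, the terms in $\|h\|$ are absorbed.
\end{proof}

\section{Modulation analysis}\label{sec:mod}

To cover finite-time blow-up, we allow a forcing term. In this section $u\in C(I;\cE)\cap L^2_{\mathrm{loc}}(I;X)$ solves
\begin{equation}\label{forced}
\pa_tu=i\Delta u+if(u)+F,\qquad F\in C(I;L^2),\qquad \ff:=\sup_I\big(\|F\|_Y+\|F\|_{\dot H^1}^{1/2}\big)<\infty.
\end{equation}
We assume that $u=\cW+g$ as in Lemma~\ref{lem:dec}, and set
\[
\eps=\|g\|_*+\mu^{1/2}+\lam_1\ff,\qquad \Xi=\|g\|_X+\cD^{1/2}+\ff,\qquad \xi_j=\min\{\eps,\lam_j\Xi\}.
\]
\emph{We assume $\eps\le\eps_0$ on $I$, for a small constant $\eps_0=\eps_0(N,J)$.}

\subsection{Modulation estimates}

Let $m_{j,k}=\lam_j^2\zeta_{j,k}'$. The remainder solves
\begin{equation}\label{geq}
\pa_tg=i\Delta g+i\cN-\sum_{l,k}\lam_l^{-2}m_{l,k}e_{k;l}+F .
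\end{equation}
Call a smooth function $\psi$ \emph{admissible} if $|\nabla^n\psi|\lesssim_n(1+r)^{-2D-n}$ for all $n\geq0$. Put $\Gamma_1=-\Lambda-2$ and $\Gamma_2=i$. For admissible $\psi$, \eqref{geq} gives
\begin{equation}\label{master}
\lam_j^2\frac d{dt}\ell_j[\psi]=\ell_j[\cL^*\psi]+\sum_km_{j,k}\big(\ell_j[\Gamma_k\psi]-\la\psi,e_k\ra\big)+\la\psi_{;j},\cR_j\ra,
\end{equation}
where
\[
\cR_j=i(\cN-f'(W_{;j})g)-\sum_{l\ne j}\sum_k\lam_l^{-2}m_{l,k}e_{k;l}+F .
\]
For $\psi$ without compact support, \eqref{master} follows by truncation, since $r^{-D}W\in L^1$.

\begin{prop}[Modulation estimates]\label{prop:mod}
Let $a_j^\pm=\ell_j[\cY^\pm]$. We have the rough estimates
\begin{gather}
|m_{j,k}|\lesssim\xi_j,\qquad |m_{j,k}-\ell_j[\cL^*Z_k]|\lesssim\xi_j^{3/2},\label{rough}\\
|\lam_j^2(a_j^\pm)'\mp\kappa_0a_j^\pm|\lesssim\eps^{3/2}.\label{unstable}
\end{gather}
Moreover, there are locally Lipschitz refined parameters $\hat\zeta_j$ such that
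\begin{equation}\label{refined}
|\hat\zeta_j-\zeta_j|\lesssim\|g\|_*,\qquad \hat\zeta_j'=(\Im\Sigma_j,\,D\Re\Sigma_j)+O(\Xi^2)\quad\text{a.e.}
\end{equation}
\end{prop}

\begin{proof}
\underline{Proof of \eqref{rough} and \eqref{unstable}.} We may assume that all $\xi_l>0$. Otherwise $J=1$ and $g=F=0$, and \eqref{master} gives $m_{1,k}=0$. Let $m^*=\max_{l,k}|m_{l,k}|/\xi_l$. We have $\int W_j|F|\lesssim\lam_j^2\|F\|_*\lesssim\xi_j^2$. With \eqref{intL1} and \eqref{intcross}, this gives
\begin{equation}\label{Rj}
\int W_j|\cR_j-if'(W_{;j})c_j|\lesssim(1+m^*)\xi_j^2,\qquad \int W_j|\cR_j|\lesssim\xi_j^{3/2}+m^*\xi_j^2 .
\end{equation}
For Schwartz $\psi$ we have $|\ell_j[\psi]|\lesssim\min\{\|g\|_*,\lam_j\|g\|_X\}\le\xi_j$. So \eqref{master} with $\psi=Z_k$ yields
\[
|m_{j,k}-\ell_j[\cL^*Z_k]|\lesssim\xi_j^{3/2}+m^*\xi_j^2.
\]
Hence $m^*\lesssim1+\eps m^*$, so $m^*\lesssim1$, and \eqref{rough} follows. Taking $\psi=\cY^\pm$ gives \eqref{unstable}.

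\underline{Proof of \eqref{refined}.} We first correct $\zeta_j$ by the pairing with $\ker\cL^*$, as Gustafson, Nakanishi and Tsai \cite{GNT} do for Schr\"odinger maps. Fix $j$ and drop it from $\ell_j$, $m_{j,k}$ and $\xi_j$. Write $\pa_s=\lam_j^2\frac d{dt}$.

For a constant $z$, we have $if'(W)z=W^{p-1}(-\Im z+ip\Re z)$. Differentiating $\int W_\lam^p=\lam^D\int W^p$ gives $\int pW^{p-1}\Lambda W=-D\int W^p$. Also $c_j=z_{;j}$ for $z=\lam_j^2\bar\Sigma_j/\kappa$. Therefore
\[
\big(\la\psi_{k;j},if'(W_{;j})c_j\ra\big)_{k=1,2}=\lam_j^2(\Im\Sigma_j,D\Re\Sigma_j)=:(P_1,P_2).
\]
By \eqref{master} and \eqref{Rj},
\begin{equation}\label{first}
\pa_s\big(\zeta_{j,k}+\ell[\psi_k]\big)=P_k+\sum_{l=1}^2m_l\,\ell[\Gamma_l\psi_k]+O(\xi^2).
\end{equation}
For $N=7,8$ we have $r^2W\notin L^2$, and the sum need not be $O(\xi^2)$. We remove it by a quadratic correction.

For $n\ge0$, let $\chi_n=\chi(2^{-n}r)$ and $\tilde\chi_n=\chi_n-\chi_{n-1}$, with $\chi_{-1}=0$. Let $A_0=\{r\le2\lam_j\}$, and $A_n=\{2^{n-1}\le r/\lam_j\le2^{n+1}\}$ for $n\geq1$. Put $\beta_n=\lam_j^{-2}\int_{A_n}W_j|g|$. Since $D\ge\frac52$,
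\[
\beta_n\lesssim\min\{2^{(2-D)n}\|g\|_*,\,2^{(3-D)n}\lam_j\|g\|_X\}\le\min\{2^{-n/2},2^{n/2}\xi\},\qquad \sum_n\beta_n\lesssim\xi^{1/2}.
\]
Let $\psi$ be admissible. Then
\begin{equation}\label{nf1}
|\ell[\chi_n\psi_l]|\lesssim\min\{2^{n/2}\xi,\xi^{1/2}\},\qquad |\ell[\tilde\chi_n\psi]|\lesssim\beta_n .
\end{equation}
Both $\ell[\cL^*(\chi_n\psi_l)]$ and $\ell[\cL^*(\tilde\chi_n\psi)]$ are $O(4^{-n}\beta_n)$; for the first we use $\cL^*\psi_l=0$. Also $\la\chi_n\psi_l,e_k\ra=\delta_{kl}+O(2^{-3n})$ and $\la\tilde\chi_n\psi,e_k\ra=O(2^{-3n})$. So \eqref{master} gives
\begin{equation}\label{nf2}
\pa_s\ell[\chi_n\psi_l]=-m_l+O(2^{-3n/2}\xi+\xi^{3/2}),\qquad
|\pa_s\ell[\tilde\chi_n\psi]|\lesssim2^{-3n/2}\xi+\varpi_n .
\end{equation}
Here $\varpi_n=\xi\beta_n+\int_{A_n}W_j|\cR_j|$, and $\sum_n\varpi_n\lesssim\xi^{3/2}$ by \eqref{Rj}. Define
\[
q_l[\psi]=\sum_{n\ge0}\ell[\chi_n\psi_l]\,\ell[\tilde\chi_n\psi]=O(\|g\|_*^2).
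\]
By \eqref{nf1} and \eqref{nf2}, which also justify termwise differentiation,
\[
\big|\pa_sq_l[\psi]+m_l\ell[\psi]\big|\lesssim\sum_n\big(2^{-n}\xi^2+\xi^{3/2}\beta_n+\xi^{1/2}\varpi_n\big)\lesssim\xi^2 .
\]
Set $\hat\zeta_{j,k}=\zeta_{j,k}+\ell[\psi_k]+\sum_lq_l[\Gamma_l\psi_k]$. Then \eqref{first} gives $\pa_s\hat\zeta_{j,k}=P_k+O(\xi^2)$. Since $\xi\le\lam_j\Xi$, this is \eqref{refined}.
\end{proof}

\subsection{Spacetime estimate}

\begin{prop}\label{prop:st}
We have $\|\pa_tg-i\Delta g\|_Y\lesssim\Xi$. For every $[t_0,t_1]\subset I$,
\begin{equation}\label{st}
\int_{t_0}^{t_1}\Xi^2dt\lesssim\|g(t_0)\|_+^2+\|g(t_1)\|_+^2+\sup_{[t_0,t_1]}\mu^{1/4}+(t_1-t_0)\ff^2 .
\end{equation}
\end{prop}

\begin{proof}
\underline{Step 1: The remainder.} By \eqref{geq}, $\pa_tg=i\Delta g+\sum_j\cB_jg+G$ with
\[
G=i\Big(\cN-\sum_jf'(W_{;j})g\Big)-\sum_{j,k}\lam_j^{-2}\big(m_{j,k}-\ell_j[\cL^*Z_k]\big)e_{k;j}+F.
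\]
Since $\|e_{k;j}\|_Y\simeq\lam_j$, the estimates \eqref{intY} and \eqref{rough} give
\[
\|G\|_Y\lesssim(\eps^{p-1}+\eps^{1/2})\|g\|_X+\cD^{1/2}+\ff .
\]
This proves the first claim. By \eqref{rough}, Proposition~\ref{prop:Mor} applies. After absorbing the small term, we obtain
\begin{equation}\label{st1}
\int_{t_0}^{t_1}\Xi^2\lesssim\|g(t_0)\|_+^2+\|g(t_1)\|_+^2+\int_{t_0}^{t_1}(\cD+\ff^2).
\end{equation}

\underline{Step 2: The interaction.} Let $\hat\mu_j$ and $\hat\phi_j$ be the ratios and phase differences formed from $\hat\zeta$. Let $\Phi=\sum_{j\ge2}\hat\mu_j^{1/4}\sin\hat\phi_j$. By \eqref{refined} and \eqref{Sigma},
\[
(\hat\mu_j^{1/4}\sin\hat\phi_j)'=\kappa\sigma_j\mu_j^{1/4}\Big(\frac14\sin^2\phi_j+D\cos^2\phi_j+O(\eps)\Big)+O\big(\mu_j^{1/4}(\sigma_{j-1}+\Xi^2)\big).
\]
We claim that $\mu_j^{1/4}\sigma_{j-1}=o_{\mu\to0}(1)\cD$. If $\mu_j^{D-2}\ge\mu_{j-1}^{D-1}$, then $\sigma_{j-1}/\sigma_j=\mu_{j-1}^D\mu_j^{2-D}\le\mu$. Otherwise $\mu_j\le\mu^{1/(D-2)}\mu_{j-1}$. The claim follows in both cases.

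Thus $\Phi'\ge\frac\kappa8\cD-C\mu^{1/4}\Xi^2$. Since $|\Phi|\lesssim\mu^{1/4}$, integration gives
\[
\int_{t_0}^{t_1}\cD\lesssim\sup_{[t_0,t_1]}\mu^{1/4}\cdot\Big(1+\int_{t_0}^{t_1}\Xi^2\Big).
\]
Insert this into \eqref{st1} and absorb the last term.
\end{proof}

\section{Proof of classification theorem}\label{sec:class}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
\underline{Step 1: Finiteness of the spacetime norm.} By \eqref{near}, $u$ is bounded in $\cE$ near $T_+$. If $T_+=\infty$ or $v=0$, then \eqref{decay} and Lemma~\ref{lem:dec} place $u$ in the setting of Section~\ref{sec:mod} on some interval $[t_0,T_+)$, with $F=0$ and $\eps\lesssim\delta^{1/2}$.

Suppose instead that $T_+<\infty$ and $\lam_1\to0$. Choose a radial $\varphi\in C_c^\infty(\R^N\setminus\{0\})$ with $\|\varphi-e^{iT_+\Delta}v\|_{\dot H^1}<\delta$. Then $u-\varphi$ solves \eqref{forced} with
\[
F=i\Delta\varphi+i(f(u)-f(u-\varphi)).
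\]
This function is supported in a fixed annulus and, by \eqref{Hardy}, is bounded in $H^1$. So $\ff<\infty$ and $\lam_1\ff\to0$. Hence Section~\ref{sec:mod} applies to $u-\varphi$ near $T_+$.

From now on, $\zeta$ denotes the parameters of Lemma~\ref{lem:dec}. They differ from the given ones by $O(\delta^{1/2})$. In all cases $g$ is bounded in $\cE$, so \eqref{Kato} and \eqref{st} give
\begin{equation}\label{finite}
\int_{t_0}^{T_+}\Xi^2dt<\infty .
\end{equation}
By Proposition~\ref{prop:st} and \eqref{Kato}, $e^{-it\Delta}g(t)$ converges in $\cE$ to some $u_+$.

\underline{Step 2: Global existence.} Suppose $T_+<\infty$. By \eqref{refined}, $|\hat\zeta_j'|\lesssim\sigma_j+\Xi^2$. We have $\sigma_1=0$, and $\sigma_j\le\lam_{j-1}^{-2}$ for $j\ge2$. Induction on $j$ shows that every $\zeta_j$ is bounded. This excludes $\lam_1\to0$. In the case $v=0$, it shows that $u=\cW+g$ stays in a compact subset of $\cE$, which contradicts the maximality of $T_+$.

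\underline{Step 3: Phases and rates.} Now $T_+=\infty$. By \eqref{decay}, $\|g\|_*\to0$, so $\hat\zeta_j-\zeta_j\to0$. By \eqref{finite}, we can add to $\hat\zeta_j$ the integral over $[t,\infty)$ of the error in \eqref{refined}. This gives functions $\tilde\zeta_j=(\log\tilde\lam_j,\tilde\theta_j)$ with
\[
\tilde\zeta_j=\zeta_j+o(1),\qquad \tilde\zeta_j'=(\Im\Sigma_j,D\Re\Sigma_j).
\]
In particular $\zeta_1$ converges. By symmetry we may assume that $\zeta_1\to0$.

Let $j\ge2$, and suppose that $\lam_l/\lam_l^{\ex}\to1$ and $e^{i\theta_l}\to(-i)^{l-1}$ for all $l<j$. Then $\mu_{j-1}\to0$, $\theta_{j-1}$ converges, and $\lam_j\le\lam_{j-1}\lesssim1$. Introduce the time $s=\int_{t_0}^t\kappa\sigma_j$. If $s$ were bounded, then $\tilde\zeta_j$ would converge, and hence $\sigma_j=\lam_j^{D-2}\lam_{j-1}^{-D}\gtrsim1$, which is absurd. So $s\to\infty$.

Put $S=\sin(\tilde\theta_j-\lim\theta_{j-1})$. By \eqref{Sigma},
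\[
\frac{dS}{ds}=D(1-S^2)+o(1),\qquad \frac d{ds}\log\tilde\lam_j=S+o(1).
\]
The first equation implies that $S\to1$ or $S\to-1$. Since $\lam_j$ is bounded above, the second rules out $S\to1$. Hence $e^{i\phi_j}\to-i$, and
\[
(\tilde\lam_j^{2-D})'=(D-2)\kappa\gamma_{j-1}^{-D}t^{D\alpha_{j-1}}(1+o(1)).
\]
Integrating, and using $1+D\alpha_{j-1}=(D-2)\alpha_j$ and \eqref{constants}, we get $\lam_j/\lam_j^{\ex}\to1$. This closes the induction and proves \eqref{tower}.
\end{proof}

\section{Proof of construction theorem}\label{sec:exist}

By symmetry we may take $\lam_\infty=1$ and $\theta_\infty=0$. Let $\zeta_j^{\ex}=(\log\lam_j^{\ex},\theta_j^{\ex})$, $v(t)=e^{it\Delta}u_+$, and
\[
\varrho(t)=t^{-1}+\sup_{s\ge t}\|v(s)\|_*+\|v\|_{L^2([t,\infty);X)}.
\]
By \eqref{Kato} and \eqref{decay}, $\varrho$ decreases to $0$. Fix a positive nonincreasing $C^1$ function $\eta$ such that, as $t\to\infty$,
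\begin{equation}\label{eta}
\eta\to0,\qquad t\eta'/\eta\to0,\qquad \varrho^c=o(\eta^2)\quad\text{for every }c>0 .
\end{equation}
For instance, take $t_{n+1}\ge2t_n$ with $\varrho(t_n)\le e^{-n}$, set $\eta(t_n)=1/n$, and interpolate smoothly in $\log t$.

\subsection{Family of final data and bootstrap proposition}

Let $T$ be large and let $\mathbf b=(b_1,\dots,b_J,n_2,\dots,n_J)\in[-1,1]^{2J-1}$. With $n_1=0$, prescribe
\[
\zeta_j(T)=\zeta_j^{\ex}(T)+(n_j\eta(T)^{1/j},0),\qquad u(T)=\cW(\zeta(T))+v(T)+w(T).
\]
Here $w(T)$ is chosen so that $g(T)=v(T)+w(T)$ satisfies
\[
\ell_j[Z_k]=0,\qquad a_j^+=0,\qquad a_j^-=b_j\eta(T).
\]
To find it, fix four functions in $C_c^\infty$ dual to $\Psi$, and take a real linear combination of their $4J$ rescalings. By \eqref{intcross}, the matrix of this linear system is $\mathrm{Id}+O(\mu^{1/2})$. So $w(T)$ depends continuously on $\mathbf b$, and
\begin{equation}\label{wT}
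\|w(T)\|_{\dot H^1}\lesssim\eta(T).
\end{equation}

Solve \eqref{NLS} backward from $T$, decompose $u=\cW+g$ by Lemma~\ref{lem:dec}, and let $w=g-v$. Define the $C^1$ functions
\[
(\nu_j,\omega_j)(t)=\zeta_j(T)-\int_t^T(\Im\Sigma_j,D\Re\Sigma_j)\,dt'-\zeta_j^{\ex}(t).
\]
Note that $\nu_1=\omega_1=0$ and $\omega_j(T)=0$. The shooting variable is
\[
\mathbf B(t)=\Big((a_j^-/\eta)_{1\le j\le J},\,(\nu_j/\eta^{1/j})_{2\le j\le J}\Big),\qquad \mathbf B(T)=\mathbf b .
\]

\begin{prop}[Main bootstrap]\label{prop:boot}
There are $K,T_0\ge1$, independent of $T$ and $\mathbf b$, with the following property. Suppose that $T_0\le t_*\le T$, and that on $[t_*,T]$
\begin{equation}\label{boot}
\|w\|_{\dot H^1}\le K\eta,\qquad |\zeta-\zeta^{\ex}|\le1,\qquad \mathbf B\in[-1,1]^{2J-1}.
\end{equation}
Then the following hold on $[t_*,T]$.
\begin{enumerate}
\item (Improved bounds) $\|w\|_{\dot H^1}\le\frac12K\eta$, $|\zeta-\zeta^{\ex}|\le CK\eta^{1/J}\le\frac12$, and $\int_{t_*}^T\Xi^2\le1$.
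\item (Shooting property) Whenever a component of $\mathbf B$ has modulus $1$, its modulus has strictly negative time derivative.
\end{enumerate}
\end{prop}

\begin{proof}
Implicit constants are independent of $K$, and $o(\cdot)$ refers to $T_0\to\infty$ with $K$ and $u_+$ fixed.

\underline{Step 1: Spacetime bound.} By \eqref{boot} and \eqref{eta}, we have $\mu\lesssim t^{-\alpha_2}$ and $\eps+\|g\|_+\lesssim K\eta$. Proposition~\ref{prop:st} and \eqref{refined} give
\begin{equation}\label{b1}
\int_t^T\Xi^2\lesssim K^2\eta(t)^2,\qquad \zeta_j-\zeta_j^{\ex}=(\nu_j,\omega_j)+O(K\eta).
\end{equation}

\underline{Step 2: Backward stable modes.} Suppose that $y\in C^1$ satisfies $y(T)=0$, and that $yy'>0$ whenever $|y|=\eta^c$, for some fixed $c>0$. Then $|y|<\eta^c$ on $[t_*,T]$. Indeed, at the last time of equality, $|y|-\eta^c$ would be strictly increasing.

By \eqref{unstable}, $\lam_j^2(a_j^+)'=\kappa_0a_j^++o(\eta)$, so $|a_j^+|\le\eta$. By \eqref{Sigma} and \eqref{b1}, for $j\geq2$,
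\[
\omega_j'=D\kappa\sigma_j\big(\sin(\omega_j-\omega_{j-1})+O(K\eta)\big).
\]
Induction on $j$ gives $|\omega_j|\le\eta^{1/j}$. With \eqref{b1}, this proves the bound on $\zeta-\zeta^{\ex}$.

\underline{Step 3: Energy.} By Hardy's inequality and \eqref{eta},
\[
\|v\|_{L^{p+1}}\lesssim\big(\|v\|_*^{p-1}\|u_+\|_{\dot H^1}^2\big)^{\frac1{p+1}}=o(\eta^2).
\]
Also $\la\nabla v,\nabla\cW\ra=\sum_j\la v,f(W_{;j})\ra=o(\eta^2)$. So \eqref{intE} gives
\[
E[u]=JE[W]+\tfrac12\|u_+\|_{\dot H^1}^2+\la\nabla v,\nabla w\ra+\tfrac12\cQ_\zeta(w)+o(\eta^2).
\]
Since $v$ is a free wave, Duhamel's formula and Proposition~\ref{prop:st} give
\[
\Big|\big[\la\nabla v,\nabla w\ra\big]_t^T\Big|\le\int_t^T\|v\|_X\|\pa_tg-i\Delta g\|_Y\lesssim\varrho(t).
\]
By energy conservation and \eqref{wT}, $\cQ_\zeta(w(t))\lesssim\eta(t)^2$. The pairings of $w$ in Lemma~\ref{lem:coer} differ from those of $g$ by $O(\varrho)$, so they are $O(\eta)$. Hence $\|w\|_{\dot H^1}\le C\eta$ with $C$ independent of $K$. We fix $K\ge2C$, also larger than twice the constant in \eqref{wT}.

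\underline{Step 4: Shooting property.} If $|a_j^-|=\eta$, then \eqref{unstable}, \eqref{eta} and $\lam_j\lesssim1$ give
\[
\frac d{dt}\log\frac{|a_j^-|}{\eta}=\frac{-\kappa_0+o(1)}{\lam_j^2}+\frac{o(1)}t<0 .
\]
For $j\ge2$, \eqref{Sigma}, \eqref{b1} and Step~2 give
\[
\nu_j'=\frac{\alpha_j}t+\Im\Sigma_j
=\frac{\alpha_j}t\Big(1-e^{(D-2)\nu_j-D\nu_{j-1}}+O(K\eta+\eta^{2/j})\Big)
=-\frac{\alpha_j}t\big((D-2)\nu_j+o(\eta^{1/j})\big).
\]
Since $t\eta'/\eta\to0$, the function $|\nu_j|/\eta^{1/j}$ has negative derivative when it equals $1$.
\end{proof}

\subsection{Shooting and passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Fix $T>T_0$. Let $t_*(\mathbf b)$ be the infimum of those $t\ge T_0$ for which $u$ exists and satisfies \eqref{boot} on $[t,T]$. By Propositions~\ref{prop:boot} and \ref{prop:st}, $g(t)$ converges in $\cE$ as $t\downarrow t_*$, and $\zeta$ stays bounded. So $u$ extends to a neighborhood of $t_*$.

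Suppose that $t_*(\mathbf b)>T_0$ for every $\mathbf b$. By the improved bounds, $\mathbf B(t_*)$ lies on the boundary of the cube. By the shooting property, $\mathbf B$ lies in the open cube on $(t_*,T]$, and outside the closed cube just before $t_*$. Continuous dependence then shows that $t_*$ is continuous in $\mathbf b$. Also $t_*=T$ when $\mathbf b$ is on the boundary. So $\mathbf b\mapsto\mathbf B(t_*)$ retracts the cube onto its boundary, which contradicts Brouwer's theorem.

Taking $T=T_n\to\infty$, we obtain solutions $u_n$ on $[T_0,T_n]$ with
\begin{equation}\label{un}
\|u_n(t)-\cW(\zeta^{\ex}(t))-v(t)\|_{\dot H^1}\lesssim K\eta(t)^{1/J}.
\end{equation}
On each compact time interval, $u_n$ is bounded in $L^\infty_t\cE\cap L^2_tX$, and $\pa_tu_n$ is bounded in $L^\infty_t\dot H^{-1}$. A subsequence therefore converges in $C_tL^2_{\mathrm{loc}}$, and weakly in $\cE$ at every time, to a distributional solution $u$ on $[T_0,\infty)$.

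The limit belongs to $L^\infty_t\cE\cap L^2_{t,\mathrm{loc}}X$, and $\|f(u)\|_Y\lesssim\|u\|_*^{p-1}\|u\|_X$. By Duhamel's formula and \eqref{Kato}, $u\in C_t\cE$, so it is the solution given by the Cauchy theory. By weak lower semicontinuity, $u$ satisfies \eqref{un}. This proves \eqref{tower}.
\end{proof}

\appendix

\section{Proof of multi-bubble interaction estimates}\label{app:int}

We prove Lemma~\ref{lem:int}, with the conventions $\lam_0=\infty$ and $\lam_{J+1}=0$. Since $\lam_j^2\cD\ge\mu_j^{D+1/4}+\mu_{j+1}^{D-7/4}$ and $D\ge\frac52$, we have
\begin{equation}\label{A1}
\mu_j^{D/2+1/8}+\mu_{j+1}^{D/2-3/4}\lesssim\xi_j .
\end{equation}
In particular,
\begin{equation}\label{A2}
\mu_j^{D-1}+\mu_{j+1}^{D-2}\lesssim\xi_j,\qquad \mu_j^D\lesssim\xi_j^{3/2},\qquad \mu_j^{D+1}+\mu_{j+1}^D\lesssim\xi_j^2 .
\end{equation}
We will use $\int W_j^p\simeq\lam_j^D$, $\int r^{-2D}W_j^p\simeq\lam_j^{-D}$, and
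\begin{equation}\label{A3}
W_j\lesssim\min\{\lam_j^{-D},\lam_j^Dr^{-2D}\},\qquad W_j^{p-1}\lesssim\lam_j^{a-2}r^{-a}\quad(0\le a\le4).
\end{equation}

Let $r_j=\sqrt{\lam_j\lam_{j-1}}$ and $\Omega_j=\{r_{j+1}\le r<r_j\}$. On $\Omega_j$, define $H=\sum_{l\ne j}W_{;l}$ and $h=\sum_{l\ne j}W_l$. There we have $h\lesssim\lam_{j-1}^{-D}+\lam_{j+1}^Dr^{-2D}\lesssim W_j$. Integrating these powers gives
\[
\|h\|_*+\|h\|_{L^{p+1}}\lesssim\mu^{D/2},\qquad \|r^{-2}h\|_{L^2}^2\lesssim\sum_j\sigma_j\mu_j\le\cD .
\]
Thus $z=|g|+h$ satisfies $\|z\|_*\lesssim\eps$ and $\|r^{-2}z\|_{L^2}\lesssim\Xi$.

Write $R(U,y)=f(U+y)-f(U)-f'(U)y$. On $\Omega_j$,
\begin{equation}\label{A4}
\cN=f'(W_{;j})(g+H)+R(W_{;j},g+H)-\sum_{l\ne j}f(W_{;l}).
\end{equation}
For $U\ne0$ and $1<p<2$, separating the cases $|y|\le|U|/2$ and $|y|>|U|/2$ gives
\begin{equation}\label{A5}
|R|\lesssim|U|^{p-2}|y|^2,\qquad |\pa_yR|\lesssim|y|^{p-1},\qquad |\pa_UR|\lesssim|U|^{-1}|y|^p .
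\end{equation}

\begin{proof}[Proof of \eqref{intY}]
Use \eqref{A4}, \eqref{A5}, $|r\pa_rW_{;l}|\lesssim W_l$ and $z^{p-1}\lesssim\eps^{p-1}r^{-2}$. On $\Omega_j$ we obtain
\[
\Big|r\pa_r\Big(\cN-\sum_lf'(W_{;l})g\Big)\Big|\lesssim\eps^{p-1}r^{-2}(|g|+r|\pa_rg|)+W_j^{p-1}h .
\]
The first term is controlled by \eqref{Hardy}. For the second, \eqref{A3} with $a=3$ and $a=1$ gives
\[
\|W_j^{p-1}h\|_{L^2(\Omega_j)}^2\lesssim\frac{\lam_j^2}{\lam_{j-1}^{2D}}\int_{r<r_j}r^{-6}+\frac{\lam_{j+1}^{2D}}{\lam_j^2}\int_{r>r_{j+1}}r^{-4D-2}
\lesssim\frac{\mu_j^D}{\lam_{j-1}^2}+\frac{\mu_{j+1}^D}{\lam_j^2}\lesssim\cD ,
\]
where terms involving $\lam_0$ or $\lam_{J+1}$ are absent.
\end{proof}

\begin{proof}[Proof of \eqref{intL1}]
The second bound follows from $\int W_j^p|c_j|\lesssim\mu_j^D$ and \eqref{A2}. For the first, let $V_j=W_j\sum_{l\ne j}\one_{\Omega_l}W_l^{p-1}$. On $\Omega_l$ we have $W_jW_l^{p-2}\lesssim W_j^{p-1}$. So \eqref{A4} and \eqref{A5} give
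\[
W_j|\cN-f'(W_{;j})(g+c_j)|\lesssim W_j^{p-1}z^2+V_jz+\one_{\Omega_j}\big(W_jh^p+W_j^p|H-c_j|\big)+\one_{\Omega_j^c}W_j^p|c_j| .
\]
The first term has integral $O(\min\{\eps^2,\lam_j^2\Xi^2\})=O(\xi_j^2)$.

For the second term, \eqref{A3} with $a=2$ gives $\int r^{-D}V_j\lesssim\mu^{D/2}$. Hence $\int V_jz\lesssim\eps^2$. Next, use $a=\frac34$ for $l<j$ and $a=2$ for $l>j$. With \eqref{A1}, this gives
\begin{align*}
\|r^2V_j\|_{L^2}&\lesssim\lam_j^D\lam_{j-1}^{-5/4}\|r^{5/4-2D}\|_{L^2(r>r_j)}+\lam_j^{-D}r_{j+1}^{D+1}\\
&\lesssim\lam_j\big(\mu_j^{D/2+1/8}+\mu_{j+1}^{(D+1)/2}\big)\lesssim\lam_j^2\Xi .
\end{align*}
Hence also $\int V_jz\lesssim\lam_j^2\Xi^2$.

Finally, $|H-c_j|\lesssim\mu_j\lam_{j-1}^{-D}+\lam_{j+1}^Dr^{-2D}$ on $\Omega_j$. By \eqref{A3},
\[
\int_{\Omega_j}W_jh^p\lesssim\mu_j^{D+1}+\mu_{j+1}^{D+1},\qquad \int_{\Omega_j^c}W_j^p\lesssim\lam_j^D(\mu_j+\mu_{j+1}^{D+1}).
\]
So the remaining terms have integral $O(\mu_j^{D+1}+\mu_{j+1}^D)=O(\xi_j^2)$.
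\end{proof}

\begin{proof}[Proof of \eqref{intcross}]
By \eqref{A3}, the quantity $\lam_l^{-2}\int W_jW_l$ is $O((\lam_j/\lam_l)^D)$ for $l<j$, and $O((\lam_l/\lam_j)^{D-2})$ for $l>j$. In the first case $\xi_l\le(\lam_l/\lam_j)\xi_j$, and in the second $\xi_l\le\xi_j$. Now use \eqref{A2}.
\end{proof}

\begin{proof}[Proof of \eqref{intE}]
Since $f'$ is H\"older continuous of order $p-1$, the second-order Taylor expansion of $E$ at $\cW$ has error $O(\|w\|_{\dot H^1}^{p+1})$. On $\Omega_l$,
\begin{gather*}
\Big||\cW|^{p+1}-\sum_jW_j^{p+1}\Big|+\sum_{j\ne j'}W_j^pW_{j'}\lesssim W_l^ph,\\
\Big|f(\cW)-\sum_jf(W_{;j})\Big|\lesssim W_l^{p-1}h,\qquad \Big|f'(\cW)-\sum_jf'(W_{;j})\Big|\lesssim h^{p-1}.
\end{gather*}
Use $-\Delta W_{;j}=f(W_{;j})$ and H\"older's inequality. The three Taylor terms then differ from $JE[W]$, $0$ and $\frac12\cQ_\zeta(w)$ by $O(\|h\|_{L^{p+1}}^{p-1})=O(\mu)$.
\end{proof}

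\section{Absence of outgoing solutions}

Step~1 below reduces the following lemma to the absence of nonzero embedded eigenvalues, which is a theorem of T.~Kim \cite{TKim1}. For completeness, Steps~2 and 3 prove directly the radial case that we need.

\begin{lem}\label{lem:spec}
Let $\tau>0$. Suppose that smooth complex-valued functions $a,b\in X$ satisfy $L_+a=-\tau b$, $L_-b=-\tau a$, and $r^{\frac{N-1}2}\pa_r(a-b)=ce^{i\sqrt\tau r}+o(1)$ as $r\to\infty$, for some $c\in\mathbb C$. Then $a=b=0$.
\end{lem}

\begin{proof}
\underline{Step 1: Exponential decay.} The vector $y=r^{\frac{N-1}2}(a-b,a+b)$ solves
\[
-y''+Uy=\operatorname{diag}(\tau,-\tau)y,
\]
where $U=O(r^{-2})$ is real and symmetric. By Levinson's theorem \cite[Chapter~3, Theorem~8.1]{CL}, there is a basis of solutions of the form $e^{\pm i\sqrt\tau r}((1,0)+o(1))$ and $e^{\pm\sqrt\tau r}((0,1)+o(1))$, with the corresponding asymptotics for $y'$.

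The growing solution does not occur in $y$, because $a,b\in X$. The incoming one does not occur by hypothesis. The flux $\Im(\bar y\cdot y')$ is constant and vanishes at $r=0$, so the outgoing one does not occur either. Thus $y$ is a multiple of the decaying solution, which is real. If $y\ne0$, we may therefore assume that $a,b$ are real, exponentially decaying, and positive for large $r$.

\underline{Step 2: A positive test function.} Given $r_0\ge0$, let $\varphi$ solve $L_+\varphi=-W$ with $\varphi(r_0)=\varphi'(r_0)=0$; for $r_0=0$ we take the smooth solution. It grows at most polynomially. We claim that $\varphi>0$ on $(r_0,\infty)$.

Write $\varphi=Wq(z)$, with the stereographic variable $z=\frac{r^2-N(N-2)}{r^2+N(N-2)}$, and let $z_0=z(r_0)$. The equation becomes
\[
(1-z^2)q''-Nzq'+Nq=N(N-2)(1-z)^{-2}.
\]
Differentiating gives $(1-z^2)q'''-(N+2)zq''>0$. So $(1-z^2)^{\frac{N+2}2}q''$ is strictly increasing. At $z_0$ this quantity is positive if $r_0>0$, and zero if $r_0=0$. Hence $q$ is strictly convex on $(z_0,1)$.

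We have $q(z_0)=0$. Also $q'(z_0)=0$ if $r_0>0$, while the equation gives $q'(-1)=\frac{N-2}4$ if $r_0=0$. The claim follows.

\underline{Step 3: Contradiction.} Let $m(r)=\int_r^\infty Wa\,s^{N-1}ds$, which is positive for large $r$. From $L_-W=0$ and $L_-b=-\tau a$ we obtain
\[
r^{N-1}W^2(b/W)'=-\tau m .
\]
In particular $m(0)=0$. Let $r_0\ge0$ be the largest zero of $m$. On $(r_0,\infty)$, the function $b/W$ decreases to $0$, so $b>0$ there. With $\varphi$ from Step~2, Green's formula gives
\[
0=m(r_0)=-\int_{r_0}^\infty a\,L_+\varphi\,r^{N-1}dr=\tau\int_{r_0}^\infty\varphi b\,r^{N-1}dr>0,
\]
a contradiction.
\end{proof}

\end{document}
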